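\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amscd}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propos}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\extd}{\mathrm{d}}
\newcommand{\tens}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\pf}{\noindent{\bf Proof:}\quad}
\newcommand{\epf}{\quad$\square$\medskip}

\title{Holomorphic connections, noncommuting differential operators and bundles that are not topologically flat}
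\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the topological form of Atiyah's question on holomorphic connections: if a vector bundle on a compact K\"ahler manifold has a holomorphic connection, must the underlying smooth bundle have a flat connection? The answer is shown to be no. There is a bundle of rank $135$ on a smooth projective variety of dimension $25$ which has a holomorphic connection, although even its underlying real bundle has no flat connection. There are examples in every higher rank. No deformation of such a bundle, or of its base, can make it flat. The connection is built from derivatives along the two factors of a product, which need not commute. The obstruction to flatness is the trace of the map exchanging the factors.
\end{abstract}

\section{Introduction}

A vector bundle built from a representation of the fundamental group has vanishing rational Chern classes. Atiyah \cite{At1} showed that on a compact K\"ahler manifold the same holds for any bundle with a holomorphic connection, whatever its curvature. He asked whether such a bundle always has a flat holomorphic connection (see also the account in \cite{BD2}). As the evidence for this is topological, the question has a weaker form, in which the holomorphic structure is forgotten:
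\begin{quote}
Suppose that a vector bundle on a compact K\"ahler manifold has a holomorphic connection. Does the underlying smooth bundle have a flat connection?
\end{quote}
We shall call a bundle \emph{topologically flat} if its underlying smooth bundle has a flat connection. This weaker form of the question is the subject of the paper.

The published results known to us on Atiyah's question for vector bundles are all positive. On a curve every holomorphic connection is flat, and Weil's theorem \cite{We,At1} says which bundles have one. The work of Simpson \cite{Si} covers semistable bundles on projective manifolds. Biswas \cite{Bi} treated projective manifolds whose tangent bundle has nonnegative degree, under further hypotheses, and Biswas and Dumitrescu \cite{BD1,BD2} treated Calabi--Yau manifolds. The topological form is also true on every K\"ahler surface, for an elementary reason recalled in Remark~\ref{rem:surfaces}. It therefore cannot be decided by any example on a surface, nor by any bundle obtained from flat ones by extension or deformation. We have not seen it stated separately in print, and know of no earlier answer to it.

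Our main result, Theorem~\ref{thm:main}, is that the answer is no. For every $r\ge 135$ we construct a bundle of rank $r$ on a smooth projective variety which has a holomorphic connection, and whose underlying real bundle has no flat connection. For $r=135$ the variety has dimension $25$. It follows that a bundle with a holomorphic connection need not lie in any family containing a flat bundle, and need not be smoothly isomorphic to any semistable Higgs bundle. These consequences are given in Corollary~\ref{cor:main}.

One elementary step is suggested by an idea of Beggs and Brzezi\'nski \cite{BB}. They make the tensor algebra of vector fields
\[
\mathcal{T}\,\Vect A\ =\ \bigoplus_{n\ge 0}(\Vect A)^{\tens_A n}
\]
into an algebra of differential operators, which acts on all modules with connection and on their tensor products. For commutative $A$ this algebra had been studied by Kapranov \cite{Ka}. What matters here is that it imposes no commutation relation between vector fields. On the square of a curve, a module structure can therefore be built along one factor and then copied to the other by the flip $(x,y)\mapsto(y,x)$, with nothing left to check. For flat connections the two factors do commute. This forces simple objects to be tensor products, and so limits the trace of the flip. In Theorem~\ref{thm:kernel} we build a bundle of rank $135$ with connection on which the flip has trace $51$. Proposition~\ref{prop:bound} shows that a flat bundle with the same local data could have trace at most $45$.

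Several familiar devices are also used. Trading the degree of a bundle on a curve for a scalar action at a ramification point goes back to Weil \cite{We} and to Narasimhan and Seshadri \cite{NS}. The trace of the flip on a tensor square is the second Adams operation, and comparing it with the rank is reminiscent of Walker's argument for total Betti numbers \cite{Wa}. To turn a difference of traces into a difference of topological types we use Godeaux--Serre varieties \cite{Se}, as Atiyah and Hirzebruch \cite{AH} did for torsion cohomology classes.

The reader should note that our varieties have infinite fundamental group. We do not decide whether a bundle with a holomorphic connection on a simply connected projective manifold must be trivial, and we return to this at the end of the paper. Curves are smooth, connected and projective over $\C$. Connections are holomorphic unless they are said to be on a smooth or real bundle, and they are not assumed to be flat. We write $\Hom$ and $\End$ for spaces of global holomorphic maps, and $B_1\boxtimes B_2$ for the external tensor product of two bundles.

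\section{Preliminaries}

\subsection{Differential operators which do not commute}

Let $A$ be the coordinate ring of a smooth affine variety. After a choice of connection on $\Omega^1A$, Section~4 of \cite{BB} gives an associative product on $\mathcal{T}\,\Vect A$, and an action on every module with connection by repeated covariant differentiation. Horizontal maps are module maps for this action. The action on a tensor product is described in \cite[Section~8]{BB} by a crossing map, which for a single vector field is the Leibniz rule. In local coordinates the algebra is generated by the functions and by symbols $D_1,\dots,D_n$, subject only to
\[
D_i\,a-a\,D_i\ =\ \partial a/\partial x_i
\]
for each function $a$ (see \cite[Section~3.3]{Ka}). Its modules are exactly the modules with connection. Flat connections are the modules over the quotient by the further relations $D_iD_j=D_jD_i$.

On a product of two curves there are two symbols $D_1$ and $D_2$, and their actions may be specified independently. We now put this in the global form that we need.

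\begin{defin}
Let $Y=C\times C$ for a curve $C$, with projections $p_1,p_2$. Write $\extd=\extd_1+\extd_2$ according to the splitting $\Omega^1_Y=p_1^*K_C\oplus p_2^*K_C$. A connection in direction $i$ on a bundle $E$ over $Y$ is a $\C$-linear sheaf map $\nabla_i:E\to p_i^*K_C\tens E$ such that $\nabla_i(a.s)=\extd_i a\tens s+a.\nabla_i s$ for all local functions $a$ and sections $s$.
\end{defin}

\begin{propos}\label{prop:free}
Let $Y=C\times C$.

(a) A connection on $B_2$ gives a connection in direction $2$ on $B_1\boxtimes B_2$, for any bundle $B_1$. If $\phi_1$ is any holomorphic bundle map and $\phi_2$ is horizontal, then $\phi_1\boxtimes\phi_2$ is horizontal in direction $2$.

(b) The kernel of a surjective bundle map which is horizontal in direction $2$ has a connection in direction $2$.

(c) Let $G$ be a finite group of automorphisms of $Y$ containing the flip $\sigma(x,y)=(y,x)$. If a $G$-equivariant bundle has a connection in direction $2$, then it has a $G$-invariant connection.
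\end{propos}
\pf For (a), set $\nabla_2(b_1\boxtimes b_2)=b_1\boxtimes\nabla b_2$ and extend by the Leibniz rule. This is well defined because $\extd_2$ kills the transition functions of $p_1^*B_1$. It also kills the matrix entries of $p_1^*\phi_1$, which gives the second statement. For (b), restrict $\nabla_2$ to the kernel.

For (c), transporting $\nabla_2$ by $\sigma$ gives a connection $\nabla_1$ in direction $1$. The sum $\nabla_1+\nabla_2$ obeys the Leibniz rule for $\extd$, so it is a connection. Connections form an affine space, and we may average over $G$.\epf

\subsection{The Atiyah class on a curve}

We recall some facts from \cite{At1}. A bundle $B$ on a curve $C$ has a class $a(B)\in H^1(C,K_C\tens B^*\tens B)$, which vanishes exactly when $B$ has a connection. This class is natural for pullbacks, and $a(B\tens L)=a(B)+a(L)\tens\id$ for a line bundle $L$. Its trace in $H^1(C,K_C)\cong\C$ is a fixed nonzero multiple of $\deg B$.

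\begin{lemma}\label{lem:atiyah}
Suppose that $\End(B)=\C$. Let $f:\wt C\to C$ be a finite map of curves, and $L$ a line bundle on $\wt C$ with $\deg(f^*B\tens L)=0$. Then $f^*B\tens L$ has a connection.
\end{lemma}
\pf By Serre duality $H^1(C,K_C\tens B^*\tens B)$ is one dimensional. The map $\alpha\mapsto\alpha\tens\id$ from $H^1(C,K_C)$ into it is injective, as we see by taking traces, so $a(B)$ has the form $\alpha\tens\id$. Hence $a(f^*B\tens L)=\wt\alpha\tens\id$ for some $\wt\alpha\in H^1(\wt C,K_{\wt C})$. Taking the trace gives $\wt\alpha=0$.\epf

\subsection{Free actions and lens spaces}\label{sec:lens}

For every finite group $G$ and every $m\ge 2$ there are a projective space $\PP$ with a linear $G$-action, and a smooth $G$-stable complete intersection $Z\subset\PP$ of dimension $m$ on which $G$ acts freely \cite[Proposition~15]{Se}. By the Lefschetz theorem $\pi_i(\PP,Z)=0$ for $i\le m$. In particular $Z$ is simply connected. We call $Z$ a Godeaux--Serre variety for $G$.

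If $\gamma$ generates a cyclic group of order $\ell$, we let it act on the sphere $S^{2e-1}\subset\C^e$ by the scalar $\exp(2\pi i/\ell)$. A representation $U$ of $\langle\gamma\rangle$ then gives a bundle $(S^{2e-1}\times U)/\langle\gamma\rangle$ on the lens space $S^{2e-1}/\langle\gamma\rangle$.

\begin{lemma}\label{lem:sphere}
If $\dim Z=2e-1$, then for each $\gamma\in G$ there is a continuous $\langle\gamma\rangle$-equivariant map $S^{2e-1}\to Z$.
\end{lemma}
\pf An eigenvector of $\gamma$ gives a fixed point in $\PP$, and the constant map to that point is equivariant. The sphere is a free $\langle\gamma\rangle$-CW complex of dimension $2e-1$, and $\pi_i(\PP,Z)=0$ for $i\le 2e-1$. So the map can be pushed into $Z$ by an equivariant homotopy, one orbit of cells at a time.\epf

\begin{lemma}\label{lem:lens}
Let $\gamma$ have order $\ell\in\{2,3\}$. Let $U$ and $U'$ be complex representations of $\langle\gamma\rangle$ of dimension $n$, where $4n^2<3^e$. If they give isomorphic bundles on $S^{2e-1}/\langle\gamma\rangle$, then $\gamma$ has the same trace on $U$ and on $U'$.
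\end{lemma}
\pf The representation ring is $\Z[t]/(t^\ell-1)$. By the equivariant Thom isomorphism, the kernel of its map to $K^0(S^{2e-1}/\langle\gamma\rangle)$ is the ideal generated by $(1-t)^e$ (see \cite[Section~2.7]{At3}). So the difference of the two traces lies in $(1-\zeta)^e\,\Z[\zeta]$, where $\zeta=\exp(2\pi i/\ell)$. For $\ell=2,3$ we have $|1-\zeta|\ge\sqrt3$, and nonzero elements of $\Z[\zeta]$ have modulus at least $1$. A nonzero difference would therefore have modulus at least $3^{e/2}>2n$. This is impossible, as each trace has modulus at most $n$.\epf

\section{An unstable bundle and a lifting property}\label{sec:curve}

We shall construct two bundles $V$ and $Q$ on a curve, both of rank $3$ and degree $2$, with many maps from $V$ to $Q$. The maps will factor through a negative quotient of $V$. The degree of $V$ is restored by a line subbundle, which we choose generically.

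Begin with an elliptic curve $C_0$, a stable bundle $Q_0$ on it of rank $3$ and degree $1$ (see \cite{At2}), and a line bundle $M_0$ of degree $-1$. A stable bundle of positive degree on $C_0$ has no first cohomology. Hence $H_0=\Hom(M_0,Q_0)$ has dimension $4$. For each $y\in C_0$ the bundle $Q_0\tens M_0^{-1}(-y)$ has degree $1$, so the same vanishing shows that the evaluation map below is surjective:
\begin{equation}\label{eq:eval}
0\longrightarrow J_0\longrightarrow H_0\tens M_0\longrightarrow Q_0\longrightarrow 0\ .
\end{equation}
Its kernel $J_0$ is a line bundle of degree $-5$.

Let $\pi:C\to C_0$ be a double cover branched at $48$ points. Then $C$ has genus $25$, and $\pi_*\cO_C=\cO_{C_0}\oplus\delta^{-1}$ for a line bundle $\delta$ of degree $24$. Write $Q$, $M$ and $J$ for the pullbacks of $Q_0$, $M_0$ and $J_0$. They have degrees $2$, $-2$ and $-10$. The projection formula and the stability of $Q_0$ give
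\begin{equation}\label{eq:homs}
\End(Q)=\C\ ,\qquad \dim\Hom(J,M)=4\ .
\end{equation}

\begin{lemma}\label{lem:V}
There are a line bundle $L$ of degree $6$ on $C$ and an extension
\begin{equation}\label{eq:V}
0\longrightarrow L\longrightarrow V\xrightarrow{\ (\epsilon_1,\epsilon_2)\ } M\oplus M\longrightarrow 0
\end{equation}
such that $\Hom(J,V)=0$. For any such extension $\Hom(L,V)$ is spanned by the inclusion, and $\End(V)=\C$.
\end{lemma}
\pf The line bundle $L\tens J^{-1}$ has degree $16$, which is less than the genus. So we can choose $L$ with $\Hom(J,L)=0$. By Riemann--Roch, $\Ext^1(J,L)$ then has dimension $24-16=8$.

For an extension with class $\xi\in\Ext^1(M\oplus M,L)$, the space $\Hom(J,V)$ consists of those $\phi:J\to M\oplus M$ with $\phi^*\xi=0$. A nonzero $\phi$ is an injection of sheaves, and $\Ext^2$ vanishes on a curve, so
\[
\phi^*:\Ext^1(M\oplus M,L)\longrightarrow\Ext^1(J,L)
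\]
is surjective. Its kernel thus has codimension $8$. By (\ref{eq:homs}), the nonzero maps $\phi$ up to scalars form a projective space of dimension $7$. The union of all the kernels therefore has codimension at least $1$, and we take $\xi$ outside it.

Comparing degrees gives $\Hom(L,M)=0$, so every map $L\to V$ is a multiple of the inclusion. An endomorphism of $V$ therefore differs from a scalar by a map factoring through $M\oplus M$. But $\Hom(M,V)=0$, since a nonzero map $M\to V$ could be composed with a nonzero map $J\to M$.\epf

Fix such a $V$, which has rank $3$ and degree $2$. For $i=1,2$ let $H_i\subset\Hom(V,Q)$ be the four dimensional space of maps $\pi^*(s)\circ\epsilon_i$ with $s\in H_0$. Set
\[
H\ =\ H_1\oplus H_2\ ,\qquad W\ =\ H_1\tens H_2\ ,
\]
so that $\dim W=16$. By (\ref{eq:eval}) the evaluation map $\ev:H\tens V\to Q$ is surjective. Define a bundle map $\beta:W\tens V\to H\tens Q$ by
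\begin{equation}\label{eq:beta}
\beta(h_1\tens h_2\tens v)\ =\ h_1\tens h_2(v)-h_2\tens h_1(v)\ .
\end{equation}

\begin{lemma}\label{lem:beta}
The map $\beta$ is surjective. If $N$ is its kernel, then every holomorphic map $N\to V$ extends to $W\tens V$.
\end{lemma}
\pf The map $\beta$ kills $W\tens L$, so it factors through $W\tens(M\oplus M)$. On the second copy of $M$ it is the tensor product of $H_1$ with the evaluation map $H_2\tens M\to Q$, and takes values in $H_1\tens Q$. On the first copy it is minus the tensor product of $H_2$ with the evaluation map $H_1\tens M\to Q$, and takes values in $H_2\tens Q$. By (\ref{eq:eval}) we see that $\beta$ is surjective, and that there is an exact sequence
\[
0\longrightarrow W\tens L\longrightarrow N\longrightarrow J^{\oplus 8}\longrightarrow 0\ .
\]
Now take $\phi:N\to V$. By Lemma~\ref{lem:V} its restriction to $W\tens L$ agrees with $\lambda\tens\id_V$ for some linear form $\lambda$ on $W$. The difference between $\phi$ and the restriction of $\lambda\tens\id_V$ to $N$ factors through $J^{\oplus 8}$. It is zero because $\Hom(J,V)=0$.\epf

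The reason for arranging this extension property is that it is Serre dual to the following statement, which will let us correct a connection.

\begin{propos}\label{prop:lift}
Every holomorphic map $\psi:W\tens V\to K_C\tens H\tens Q$ has the form $(\id\tens\beta)\,\omega$ for some holomorphic map $\omega:W\tens V\to K_C\tens W\tens V$.
\end{propos}
\pf The domain is a sum of copies of $V$, so it is enough to lift maps $V\to K_C\tens H\tens Q$. Tensor the sequence $0\to N\to W\tens V\to H\tens Q\to 0$ with $K_C\tens V^*$. By the long exact cohomology sequence, all such maps lift provided that
\[
H^1(C,K_C\tens V^*\tens N)\longrightarrow H^1(C,K_C\tens V^*\tens W\tens V)
\]
is injective. The Serre dual of this map is the restriction $\Hom(W\tens V,V)\to\Hom(N,V)$, which is surjective by Lemma~\ref{lem:beta}.\epf

\section{A kernel on the square of a curve}\label{sec:square}

The bundles $V$ and $Q$ have nonzero degree, so they do not yet have connections. We remove the degree on a cover, in a way which leaves a record at a fixed point.

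Choose two distinct points $p,p'\in C$. Let $f:\wt C\to C$ be a cyclic cover of degree $3$ branched exactly at $p$ and $p'$, with mutually inverse local monodromies. Let $\tau$ generate its Galois group, and let $\wt p,\wt p\,'$ be the two fixed points of $\tau$. Define
\[
\wt V\ =\ f^*V\tens\cO(-2\wt p)\ ,\qquad \wt Q\ =\ f^*Q\tens\cO(-2\wt p)\ .
\]
Both bundles have degree zero. They are $\tau$-equivariant, using the natural action on the ideal sheaf $\cO(-2\wt p)$. On the fibres of $\wt V$ and $\wt Q$ at $\wt p$, the element $\tau$ acts by the same scalar, a primitive cube root of unity. On their fibres at $\wt p\,'$ it acts trivially.

The elements of $H$, and the maps $\ev$ and $\beta$, pull back to equivariant maps on $\wt C$, for which we keep the same names. By Lemma~\ref{lem:atiyah} both $\wt V$ and $\wt Q$ have connections, and by averaging we take these to be $\tau$-invariant. We write $\nabla$ for the resulting connections on $W\tens\wt V$ and $H\tens\wt Q$, in which $W$ and $H$ are treated as constant.

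\begin{lemma}\label{lem:horiz}
There is a connection $\nabla'$ on $W\tens\wt V$ for which $\beta:(W\tens\wt V,\nabla')\to(H\tens\wt Q,\nabla)$ is horizontal.
\end{lemma}
\pf The difference $\nabla\circ\beta-(\id\tens\beta)\circ\nabla$ is a $\tau$-invariant holomorphic $1$-form with values in the pullback of $(W\tens V)^*\tens H\tens Q$. Such a form is pulled back from a holomorphic form $\psi$ on $C$. Indeed, near a fixed point with coordinate $z$, an invariant form $a(z)\,\extd z$ is $b(z^3)\,\extd(z^3)$ for a holomorphic $b$. Take $\omega$ with $(\id\tens\beta)\,\omega=\psi$ from Proposition~\ref{prop:lift}, and set $\nabla'=\nabla+f^*\omega$.\epf

Let $Y=\wt C\times\wt C$. The maps $(\tau,1)$ and $(1,\tau)$, together with the flip $\sigma$, generate a group $G$ of order $18$. Consider the bundles
\[
F^0\ =\ W\tens(\wt V\boxtimes\wt V)\ ,\qquad F^1\ =\ \wt Q\boxtimes\wt Q
\]
on $Y$. We make them $G$-equivariant by using the given actions of $\tau$, with $G$ acting trivially on $W$, and by setting
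\begin{equation}\label{eq:flip}
\sigma(w\tens v\tens v')\ =\ w\tens v'\tens v\ ,\qquad \sigma(q\tens q')\ =\ -\,q'\tens q\ .
\end{equation}
The reader should note the minus sign in the second formula. Define $\Phi:F^0\to F^1$ by
\begin{equation}\label{eq:Phi}
\Phi(h_1\tens h_2\tens v\tens v')\ =\ h_1(v)\tens h_2(v')-h_2(v)\tens h_1(v')\ .
\end{equation}
This commutes with $(\tau,1)$ and $(1,\tau)$. Exchanging $v$ and $v'$ on the right of (\ref{eq:Phi}) gives minus the flipped tensor, so $\Phi$ also commutes with $\sigma$.

\begin{theorem}\label{thm:kernel}
The kernel $E$ of $\Phi$ is a $G$-equivariant vector bundle of rank $135$ on $Y$, and it has a $G$-invariant holomorphic connection. Further:

(a) On the fibre at $(\wt p,\wt p)$, the elements $(\tau,1)$ and $(1,\tau)$ act by the same primitive cube root of unity.

(b) On the fibre at $(\wt p\,',\wt p)$, the element $(\tau,1)$ acts trivially.

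(c) On the fibre at any point of the diagonal, $\sigma$ has trace $51$.
\end{theorem}
\pf Comparing (\ref{eq:beta}) with (\ref{eq:Phi}) shows that the following diagram commutes, where the vertical identifications only move the constant factors $W$ and $H$:
\[
\begin{CD}
\wt V\boxtimes(W\tens\wt V) @>{\id\,\boxtimes\,\beta}>> \wt V\boxtimes(H\tens\wt Q) @. \\
@| @| @.\\
F^0 @>>> (H\tens\wt V)\boxtimes\wt Q @>{\ev\,\boxtimes\,\id}>> F^1
\end{CD}
\]
and the composite along the bottom row is $\Phi$. Both $\beta$ and $\ev$ are surjective, so $\Phi$ is surjective. Thus $E$ is an equivariant bundle of rank $16\cdot 9-9=135$.

Give $F^0$ the connection in direction $2$ induced by $\nabla'$, and give the other two bundles those induced by $\nabla$. By Lemma~\ref{lem:horiz} and Proposition~\ref{prop:free}(a), the map $\id\boxtimes\beta$ is horizontal in direction $2$. So is $\ev\boxtimes\id$, as $\ev$ involves only the first factor. Parts (b) and (c) of Proposition~\ref{prop:free} now give an invariant connection on $E$.

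Statements (a) and (b) hold for $F^0$, and hence for its subbundle $E$. For (c), the flip on the tensor square of a three dimensional space has trace $3$. By (\ref{eq:flip}), $\sigma$ therefore has trace $48$ on $F^0$ and $-3$ on $F^1$ at each point of the diagonal. Its trace on $E$ is $48-(-3)=51$.\epf

At no point have we asked that the derivatives in the two directions commute. The next section shows that no invariant connection on $E$ could have this property.

\section{The trace of the flip for flat bundles}\label{sec:flat}

Let $\DD$ be the universal cover of $\wt C$, and let $\Gamma$ be the group of all lifts to $\DD$ of the powers of $\tau$. This is a Fuchsian group with two cone points, and has the standard presentation
\begin{equation}\label{eq:Gamma}
\Gamma\ =\ \Big\langle\, a_1,b_1,\dots,a_{25},b_{25},c,c'\ \Big|\ \prod_i[a_i,b_i]\;c\,c'=1\,,\ c^3=c'^{\,3}=1\,\Big\rangle\ .
\end{equation}
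Here $c$ fixes a point $u\in\DD$ above $\wt p$, and $c'$ fixes a point $u'$ above $\wt p\,'$. The group of all lifts of elements of $G$ to $\DD\times\DD$ is
\[
\Pi\ =\ (\Gamma\times\Gamma)\rtimes\langle\sigma\rangle\ .
\]
The kernel of $\Pi\to G$ is $\pi_1(Y)$. This is torsion free, so an element of finite order in $\Pi$ has the same order as its image in $G$.

\begin{propos}\label{prop:bound}
Let $\rho$ be a complex representation of $\Pi$ of finite dimension $n$, such that $\rho(c,c^{-1})$ and $\rho(c',1)$ are the identity. If $m$ is the multiplicity of the eigenvalue $1$ of $\rho(c,1)$, then
\[
|\tr\,\rho(\sigma)|\ \le\ m+\frac{n-m}{3}\ .
\]
\end{propos}
\pf The hypotheses pass to composition factors, and the trace, $n$ and $m$ are all additive. So we may assume that $\rho$ is irreducible.

By hypothesis $\rho(c,1)=\rho(1,c)$. This operator commutes with the images of $1\times\Gamma$, of $\Gamma\times 1$ and of $\sigma$, so it is a scalar $\zeta$, with $\zeta^3=1$. If $\zeta=1$ then $m=n$, and the inequality holds because $\sigma^2=1$. Suppose from now on that $\zeta\ne1$, so that $m=0$.

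If the restriction of $\rho$ to $\Gamma\times\Gamma$ is reducible, take an irreducible subspace $U_0$ for it. Then the whole space is $U_0\oplus\rho(\sigma)U_0$. As $\rho(\sigma)$ exchanges the summands, its trace is zero.

If the restriction is irreducible, it is an external tensor product $U\boxtimes U'$ of irreducible representations of $\Gamma$. Conjugation by $\sigma$ shows that $U\cong U'$. On identifying them, Schur's lemma makes $\rho(\sigma)$ a scalar multiple of the flip of $U\tens U$, and $\sigma^2=1$ makes the scalar $\pm1$. Writing $d=\dim U$, we have $n=d^2$ and $|\tr\,\rho(\sigma)|=d$. On $U$ the element $c$ acts by $\zeta$ and $c'$ acts trivially. Taking determinants in the first relation of (\ref{eq:Gamma}) gives $\zeta^d=1$. So $d\ge3$, and hence $d\le n/3$.\epf

\section{A bundle which is not topologically flat}

It remains to replace the action of $G$ by a free one, in such a way that the traces at fixed points can still be read from the topology of the bundle.

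\begin{theorem}\label{thm:main}
Let $r\ge135$, and let $e$ be a positive integer with $3^e>16r^2$. There are a smooth complex projective variety $X$ of dimension $2e+1$ and a holomorphic vector bundle $\cE$ of rank $r$ on $X$, such that $\cE$ has a holomorphic connection but the real vector bundle underlying $\cE$ has no flat connection. In particular $\cE$ is not topologically flat. For $r=135$ we may take $\dim X=25$.
\end{theorem}
\pf Write $r=135+j$. Let $E_r=E\oplus\cO_Y^{\oplus j}$, where $E$ is given by Theorem~\ref{thm:kernel} and $G$ acts trivially on the $j$ constant sections. Let $Z$ be a Godeaux--Serre variety for $G$ of dimension $2e-1$, and set
\[
X\ =\ (Y\times Z)/G\ ,\qquad \cE\ =\ (E_r\times Z)/G\ .
\]
The action on $Y\times Z$ is free, so $X$ is smooth and projective of dimension $2e+1$. The invariant connection on $E_r$ pulls back to $Y\times Z$ and descends to a holomorphic connection on $\cE$. As $Z$ is simply connected, the universal cover of $X$ is $\wt X=\DD\times\DD\times Z$, with covering group $\Pi$.

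Suppose that the real bundle underlying $\cE$ has a flat connection. Its complexification is $\cE\oplus\overline{\cE}$, so there is a representation $\rho:\Pi\to GL_{2r}(\C)$ and an isomorphism of topological complex vector bundles
\begin{equation}\label{eq:iso}
\cE\oplus\overline{\cE}\ \cong\ (\wt X\times\C^{2r})/\Pi\ .
\end{equation}

Let $\gamma\in\Pi$ have order $2$ or $3$, and suppose that it fixes a point $x\in\DD\times\DD$ lying over $y\in Y$. We identify $\langle\gamma\rangle$ with its image in $G$. Lemma~\ref{lem:sphere} gives an equivariant map $\kappa:S^{2e-1}\to Z$. Then $s\mapsto(x,\kappa(s))$ is an equivariant map to $\wt X$, and so induces a map from the lens space $S^{2e-1}/\langle\gamma\rangle$ to $X$. Under this map, the right hand side of (\ref{eq:iso}) pulls back to the bundle given by the restriction of $\rho$ to $\langle\gamma\rangle$. The left hand side pulls back to the bundle given by the action of $\gamma$ on the sum of the fibre $(E_r)_y$ and its conjugate. Lemma~\ref{lem:lens} applies with $n=2r$, and shows that
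\begin{equation}\label{eq:traces}
\tr\,\rho(\gamma)\ =\ 2\,\mathrm{Re}\ \tr\big(\gamma\,\big|\,(E_r)_y\big)\ .
\end{equation}

We apply (\ref{eq:traces}) to $(c,c^{-1})$, $(c,1)$ and $\sigma$ at the fixed point $(u,u)$, and to $(c',1)$ at the fixed point $(u',u)$. The images of $c$ and $c'$ are generators of $\langle\tau\rangle$, so Theorem~\ref{thm:kernel} gives
\begin{eqnarray*}
\tr\,\rho(c,c^{-1})\ =\ \tr\,\rho(c',1) &=& 2r\ ,\\
\tr\,\rho(c,1) &=& -135+2j\ ,\\
\tr\,\rho(\sigma) &=& 102+2j\ .
\end{eqnarray*}
An operator of finite order whose trace equals the dimension is the identity. So the first line shows that $\rho$ satisfies the hypotheses of Proposition~\ref{prop:bound}. If $m$ is the multiplicity of the eigenvalue $1$ of $\rho(c,1)$, then taking real parts in the second line gives
\[
m-\tfrac12(2r-m)\ =\ -135+2j\ ,
\]
so $m=2j$. Proposition~\ref{prop:bound} now says that
\[
\tr\,\rho(\sigma)\ \le\ 2j+\frac{270}{3}\ =\ 90+2j\ ,
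\]
which contradicts the third line. Finally $16\cdot135^2=291600<531441=3^{12}$, so for $r=135$ we may take $e=12$.\epf

\begin{cor}\label{cor:main}
Let $X$ and $\cE$ be as in Theorem~\ref{thm:main}.

(a) Take any family of holomorphic bundles on a smooth proper family of complex manifolds over a connected base, having $(X,\cE)$ as a member. Then no member of the family has a flat holomorphic connection.

(b) The smooth bundle underlying $\cE$ carries no structure of a semistable Higgs bundle, for any polarisation of $X$.

(c) There is a bundle with holomorphic connection on $X$ which has no nonzero proper horizontal subbundle and is not topologically flat.
\end{cor}
\pf For (a), such a family is locally trivial in the smooth category, and a flat holomorphic connection gives a flat connection on the underlying smooth bundle.

For (b), the rational Chern classes of $\cE$ vanish by \cite{At1}. By \cite[Theorems~1 and~2]{Si}, a semistable Higgs bundle with vanishing rational Chern classes on a projective manifold is an iterated extension of stable ones, each of whose underlying smooth bundles has a flat connection. Extensions split smoothly, so such a Higgs bundle is topologically flat.

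For (c), take a maximal chain of horizontal subbundles of $\cE$. The successive quotients have no nonzero proper horizontal subbundles, and their direct sum is smoothly isomorphic to $\cE$. They cannot all be topologically flat.\epf

\begin{remark}\label{rem:surfaces}\rm
Examples of this kind cannot exist on a compact K\"ahler manifold of dimension at most two. There a complex vector bundle is determined topologically by its rank, $c_1$ and $c_2$, and $H^4$ has no torsion. If the bundle has a holomorphic connection then $c_2=0$ and $c_1$ is torsion. It is then topologically the sum of a trivial bundle and a line bundle with torsion first Chern class, and such a line bundle is topologically flat. We have not tried to minimise the numbers $135$ and $25$, and do not know the least dimension in which an example exists.
\end{remark}

Remark~\ref{rem:surfaces} applies to $Y$, whose cohomology has no torsion, and shows that $E$ is topologically trivial once the group action is forgotten. So $\cE$ becomes topologically trivial on the \'etale cover $Y\times Z$ of $X$. To obtain a nontrivial example on a simply connected variety one might try to descend to a coarse quotient of $Y$. That would require the flip to act trivially on fibres over the diagonal, so its trace would have to equal the rank. The method given here goes beyond the bound for flat bundles, but it does not reach this extreme, because the flip exchanges the two copies of the auxiliary line bundle $L$. The simply connected case is left open.

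\begin{thebibliography}{99}

\bibitem{At1} M.F.\ Atiyah, Complex analytic connections in fibre bundles, Trans.\ Amer.\ Math.\ Soc.\ 85 (1957), 181--207.

\bibitem{At2} M.F.\ Atiyah, Vector bundles over an elliptic curve, Proc.\ London Math.\ Soc.\ (3) 7 (1957), 414--452.

\bibitem{At3} M.F.\ Atiyah, \emph{$K$-theory}, Benjamin, New York, 1967.

\bibitem{AH} M.F.\ Atiyah and F.\ Hirzebruch, Analytic cycles on complex manifolds, Topology 1 (1962), 25--45.

\bibitem{BB} E.J.\ Beggs and T.\ Brzezi\'nski, Noncommutative differential operators, Sobolev spaces and the centre of a category, arXiv preprint, August 2011.

\bibitem{Bi} I.\ Biswas, Vector bundles with holomorphic connection over a projective manifold with tangent bundle of nonnegative degree, Proc.\ Amer.\ Math.\ Soc.\ 126 (1998), 2827--2834.

\bibitem{BD1} I.\ Biswas and S.\ Dumitrescu, Branched holomorphic Cartan geometries and Calabi--Yau manifolds, arXiv:1706.04407.

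\bibitem{BD2} I.\ Biswas and S.\ Dumitrescu, Principal bundles with holomorphic connections over a K\"ahler Calabi--Yau manifold, arXiv:2312.01399.

\bibitem{Ka} M.\ Kapranov, Free Lie algebroids and the space of paths, arXiv:math/0702584.

\bibitem{NS} M.S.\ Narasimhan and C.S.\ Seshadri, Stable and unitary vector bundles on a compact Riemann surface, Ann.\ of Math.\ 82 (1965), 540--567.

\bibitem{Se} J.-P.\ Serre, Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$, in \emph{Symposium internacional de topolog\'ia algebraica}, Mexico City, 1958, 24--53.

\bibitem{Si} C.T.\ Simpson, Higgs bundles and local systems, Publ.\ Math.\ IH\'ES 75 (1992), 5--95.

\bibitem{Wa} M.E.\ Walker, Total Betti numbers of modules of finite projective dimension, Ann.\ of Math.\ 186 (2017), 641--646.

\bibitem{We} A.\ Weil, G\'en\'eralisation des fonctions ab\'eliennes, J.\ Math.\ Pures Appl.\ 17 (1938), 47--87.

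\end{thebibliography}

\end{document}
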